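# Hamilton cycles in hypergraph expanders of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** A regular graph is Hamiltonian if its nontrivial eigenvalues are a small constant fraction of its degree. We prove hypergraph analogues in which no parameter has to grow with the number of vertices. Regular high-dimensional expanders with a sufficiently good spectral gap, and degree polynomial in the spectral parameter, have tight Hamilton cycles. This covers the partite Ramanujan complexes and the Kaufman–Oppenheim complexes of large constant thickness. We also show that a constant spectral gap forces a loose Hamilton cycle in a regular hypergraph of any degree. The proof uses Lagrange inversion in $n$ complex variables in place of rotations or absorbers.

## 1. Introduction

A *tight Hamilton cycle* in an $n$-vertex $k$-graph is a cyclic ordering of the vertices in which any $k$ consecutive vertices form an edge. For a *loose Hamilton cycle* we require $(k-1)\mid n$ and ask this only of every $(k-1)$st interval, so that neighbouring edges share one vertex.

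León and Liu [22] recently showed that, with high probability, isolated vertices are the last obstruction to a loose Hamilton cycle in the random hypergraph process. Their proof, like Kahn's for perfect matchings [18], resamples edges. It does not identify a deterministic property that forces the cycle.

For graphs such a property is known. Krivelevich and Sudakov [20] conjectured that a $d$-regular graph is Hamiltonian if its nontrivial eigenvalues have modulus at most $d/C$, for a large absolute constant $C$. Draganić, Montgomery, Munhá Correia, Pokrovskiy and Sudakov [8] proved this. We obtain counterparts for hypergraphs.

A *face* of a $k$-graph $H$ is a subset of an edge. Call $H$ *$(d,\Delta)$-regular* if every face of size $k-1$ lies in $d$ edges and every vertex lies in $\Delta$ edges. The *link graph* of a face $\sigma$ with $0\le|\sigma|\le k-2$ has as vertices those $x\notin\sigma$ for which $\sigma\cup\{x\}$ is a face. It weights a pair $xy$ by the number of edges containing $\sigma\cup\{x,y\}$. We call $H$ a *one-sided $\lambda$-local spectral expander* if the random walk on each link graph has second eigenvalue at most $\lambda$. It is *two-sided* if, in addition, all these eigenvalues are at least $-\lambda$.

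**Theorem 1.1.** *For all integers $k\ge3$ and $C\ge1$ there is $\lambda_0>0$ such that the following holds for $0<\lambda\le\lambda_0$. Let $H$ be a $(d,\Delta)$-regular $k$-graph with $d\ge1/\lambda$ and $\Delta\le\lambda^{-C}$. If $H$ is a two-sided $\lambda$-local spectral expander, or a $k$-partite one-sided $\lambda$-local spectral expander, then $H$ has a tight Hamilton cycle.*

The $k$-partite Ramanujan complexes over $\mathbb F_q$ [23] and the coset complexes of Kaufman and Oppenheim [19] have $d\ge q$, $\Delta\le q^{O_k(1)}$ and $\lambda\le2/\sqrt q$ for large $q$; see [19, 26]. Thus we have the following.

**Corollary 1.2.** *For $q\ge q_0(k)$, every $k$-partite Ramanujan complex of type $\tilde A_{k-1}$ and every $(k-1)$-dimensional Kaufman–Oppenheim complex over $\mathbb F_q$ has a tight Hamilton cycle.*

For loose cycles we need no condition on links or on the size of the degree. Let all vertices of $H$ have the same positive degree, and let $(x_1,\dots,x_k)$ be a uniformly random ordered edge. Define $\lambda(H)$ as the least $\lambda$ such that
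$$\Big|\mathbb E\prod_i f_i(x_i)-\prod_i\mathbb Ef_i\Big|\le\lambda\|f_1\|_2\|f_2\|_2\prod_{i\ge3}\|f_i\|_\infty$$
for all real functions $f_i$, with norms taken in the uniform probability measure. For $k=2$ this is the largest modulus of a nontrivial normalised eigenvalue.

**Theorem 1.3.** *For every $k\ge3$ there is $\lambda_0>0$ such that every regular $n$-vertex $k$-graph $H$ with $(k-1)\mid n$ and $\lambda(H)\le\lambda_0$ has a loose Hamilton cycle.*

We next compare these results with earlier work.

Lenz, Mubayi and Mycroft [21] found loose Hamilton cycles in dense quasirandom hypergraphs. The closest predecessor of Theorem 1.3 is due to Hàn, Han and Morris [15]. At density $p$, they require the Friedman–Wigderson eigenvalue [10] to satisfy $\lambda_{\rm FW}\le\varepsilon p^{(k+1)/2}n^{k/2}$, and they assume a minimum degree bound rather than regularity. Since $\lambda(H)\le\lambda_{\rm FW}/(pn^{k/2})$, Theorem 1.3 needs only $\lambda_{\rm FW}\le\lambda_0pn^{k/2}$. It also applies at bounded degree, where $\lambda_{\rm FW}$ gives no information.

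Tight cycles have been studied under other quasirandomness conditions [1, 11], in random hypergraphs [9, 25], and in subgraphs of random hypergraphs [3]. In all these settings the vertex degrees are polynomial in $n$. At bounded degree, loose Hamiltonicity is known for random regular hypergraphs [4]. For graphs, recent work [6, 24] allows a weak spectral gap when the degree is at least polylogarithmic.

### Overview of the argument

We give each vertex a variable and study a linear functional $\mathcal L$ that detects spanning structures. If there is no Hamilton cycle, then $\mathcal L$ almost vanishes on a large family of analytic functions. We expand the constant function $1$ in this family and contradict an explicit lower bound on $\mathcal L(1)$.

Expansion keeps our functions bounded by $e^{O(n)}$ on a polydisc of large constant radius $R$. Truncating at a small linear degree therefore gains $R^{-\Omega(n)}$, which pays for all losses. The truncation resembles Barvinok's interpolation method [5], but we do not need a zero-free region for the counting polynomial.

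### Paper organisation

Section 2 sketches the proof and Section 3 collects tools. Section 4 reduces both theorems to one statement about random walks. Sections 5–8 prove that statement, and Section 9 discusses its scope.

## 2. Proof sketch

Expansion says that the polynomial counting short walks is a product of averages of the variables, plus a small error. The functional $\mathcal L$ allows us to replace these averages by $1$. A long stretch of a cycle then contributes a power of one eigenvalue $\Lambda(z)\approx1$. Inserting a vertex $v$ into the cycle contributes $z_vP_v(z)$, where $P_v\approx1$ on average over $v$.

We would like to expand $1$ in the products of the $z_vP_v$ by Lagrange inversion. The obstacle is that a particular $P_v$ can vanish, for instance when the neighbourhood of $v$ is unavailable. The inversion formula has a double pole there. We therefore start from
$$1=\prod_v\big(P_v^2+(1-P_v^2)\big).$$
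In each term, the factors $P_v^2$ cancel the poles. Terms with many factors $1-P_v^2$ vanish to high order and are negligible.

In the other terms only a few vertices are exceptional. We cover them by actual paths through a reservoir, using Haxell's theorem. These paths end at members of a sparse set of *hubs*, whose factors are treated in the same way as the $P_v$.

## 3. Preliminaries

Write $\mathbb D_R=\{z\in\mathbb C^V:|z_v|\le R\text{ for all }v\}$, $|f|_R=\sup_{\mathbb D_R}|f|$ and $z^T=\prod_{v\in T}z_v$. Cauchy's estimate gives $|[z^T]f|\le R^{-|T|}|f|_R$. For holomorphic $f$ put
$$\langle f\rangle(z)=|f(z)|+\Big(\sum_v|z_v\partial_vf(z)|^2\Big)^{1/2}.$$
This is subadditive. The product rule and Parseval's identity give
$$\langle fg\rangle\le\langle f\rangle\langle g\rangle,\qquad \langle f\rangle(z)^2\le2\,\mathbb E|f(z')|^2,\tag{3.1}$$
where $z'_v=(1+e^{i\phi_v})z_v$ for independent uniform angles $\phi_v$.

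The first lemma is the multilinear part of the Lagrange–Good formula [12, 13].

**Lemma 3.1.** *Let $f$ and $g_v$ ($v\in A$) be formal power series in $(z_v)_{v\in A}$, with $g_v(0)\ne0$. Modulo the ideal generated by the $z_v^2$,*
$$f\equiv\sum_{W\subseteq A}\kappa_W\prod_{v\in W}\frac{z_v}{g_v},\qquad\kappa_W=[z^W]\ f\cdot\det\big(\delta_{uv}g_v-z_u\partial_ug_v\big)_{v,u\in W}.$$

**Lemma 3.2** (Haxell [17]). *Let $\mathcal F_1,\dots,\mathcal F_m$ be families of sets of size at most $r$. Suppose that, for every nonempty $I\subseteq[m]$ and every set $Y$ with $|Y|\le2r|I|$, some member of $\bigcup_{i\in I}\mathcal F_i$ avoids $Y$. Then there are pairwise disjoint sets $F_i\in\mathcal F_i$.*

**Lemma 3.3.** *For a complex $t\times t$ matrix $X$ with operator norm $\|X\|$, the sum of $\prod_iX_{i,\pi(i)}$ over all $t$-cycles $\pi$ has modulus at most $(2\|X\|)^t$.*

*Proof.* As in Goulden and Jackson [14], the sum equals
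$$\sum_{S\not\ni1}\det(-X_S)\operatorname{per}(X_{[t]\setminus S}),$$
where $X_S$ is a principal submatrix. Indeed, in this expression each cycle of a permutation that avoids $1$ contributes the factor $1-1$. The determinant and permanent of a $j\times j$ matrix are matrix coefficients of its $j$th tensor power between unit vectors. So each summand has modulus at most $\|X\|^t$. ∎

The next proof uses dyadic splitting as in Harvey [16].

**Lemma 3.4.** *Fix $C$ and let $\eta$ be sufficiently small. Consider a nonnegative matrix with columns indexed by $\Omega$, entries at most $\eta$, and column sums at most $\eta^{-C}$. Keep each column independently with probability $p\ge\eta^C$. With probability at least $e^{-p|\Omega|}$, every remaining row sum lies between $\mu/4-4\sqrt\eta$ and $3\mu+4\sqrt\eta$, where $\mu$ is its expectation.*

*Proof.* Split each row into classes of entries in $[2^{-j},2^{1-j})$, where $2^j\ge1/\eta$. For one class, let $m$ be the expected number of entries kept. Call the class bad if the number kept differs from $m$ by more than $(m+2^{j/2})/2$. By Chernoff's inequality this has probability at most $2e^{-(m+2^{j/2})/10}$.

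Give this event the weight $x=e^{-2^{j/2}/20}$. A column lies in at most $2^j\eta^{-C}$ classes of index $j$, so the events involving it have total weight at most $p/100$. The class has $m/p$ columns. Hence the product of $1-x'$ over events sharing a column with it is at least $e^{-m/50}$.

The Lovász local lemma shows that no class is bad with probability at least $\prod(1-x)\ge e^{-p|\Omega|}$. Summing over the classes of a row gives the bounds. ∎

## 4. Proof of the main theorems from a theorem on walks

Fix positive integers $\ell,c,s,b$ with $c\mid s\mid b$ and $b\ge\ell+c$. Let $V$ be an $n$-set partitioned into equal parts $V_i$, $i\in\mathbb Z_c$. A *walk* is a random sequence $(x_i)_{i\in\mathbb Z}$ with the following properties.

- Its law is invariant under the shift by $s$, and $x_i$ is uniform on $V_i$.
- The *states* $\alpha_j=(x_{j+1},\dots,x_{j+\ell})$, for $s\mid j$, are uniform on a set $\Omega$.
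- Given $\alpha_0$, the sequences $(x_i)_{i\le0}$ and $(x_i)_{i>\ell}$ are independent.

A *path* is a possible value of $(x_1,\dots,x_{j+\ell})$, with $s\mid j$, that repeats no vertex. A *Hamilton cycle* is an ordering $(y_i)_{i\in\mathbb Z_n}$ of $V$ such that $(y_{j+1},\dots,y_{j+s+\ell})$ is a path whenever $s\mid j$. We call $(x_1,\dots,x_{b+\ell})$ a *block*, and put $I_0=\{1,\dots,\ell\}$ and $I_1=\{\ell+1,\dots,b\}$.

**Definition 4.1.** A walk is *$\varepsilon$-mixing* if the following hold for real functions.

- **(W1)** If $\|g\|_2,\|g'\|_2\le1$ and $|f_i|\le1$, then each of
$$\mathbb E\Big[g(\alpha_0)g'(\alpha_b)\prod_{i\in I_1}f_i(x_i)\Big]\quad\text{and}\quad\mathbb E\prod_{i\in I_0}f_i(x_i)$$
is within $\varepsilon$ of the product of the expectations of its factors.
- **(W2)** For $i\ne j$, $|\operatorname{Cov}(f(x_i),g(x_j))|\le\varepsilon\|f\|_2\|g\|_2$.
- **(W3)** Condition on the value of $\alpha_0$, or on that of a single $x_m$. Then $\mathbb P[x_i=y]\le\varepsilon$ for every other position $i$ and every vertex $y$. Also $\mathbb P[x_i=x_j]\le\varepsilon$ for all $i\ne j$.

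**Theorem 4.2.** *For all $\ell,c,s,b$ as above and every integer $C\ge1$ there is $\varepsilon_0>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. Every $\varepsilon$-mixing walk with $s\mid n$ and $|\Omega|\le\varepsilon^{-C}n$ has a Hamilton cycle.*

*Proof of Theorem 1.1 assuming Theorem 4.2.* Take $\ell=k-1$ and $b=2k$. Take $s=c=1$ in the two-sided case and $s=c=k$ in the partite case. Use the stationary walk in which each vertex is uniform among the $d$ completions of the preceding $k-1$ vertices to an edge. Any $k$ consecutive vertices form a uniform ordered edge, ordered cyclically by parts in the partite case.

Condition on at most $k-2$ coordinates of such an edge. Then functions of any two further coordinates have correlation at most $k\lambda$. In the two-sided case this is immediate. In the partite case, take mean-zero unit functions $f,g$ on two of the $r$ parts of a link. The Rayleigh quotient of $f+g$ is $\mathbb E[fg]/(r-1)$, which gives the bound.

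Revealing coordinates one at a time, as in the analysis of swap walks [2, 7], we deduce the following. If $F$ depends only on $x_{j-t},\dots,x_j$ with $0\le t<k$, then
$$\big\|\mathbb E[F\mid(x_i)_{i<j}]-\mathbb E[F\mid x_{j-t},\dots,x_{j-1}]\big\|_2\le k^2\lambda\|F\|_2.\tag{4.1}$$
Put $\varepsilon=3k^3\lambda$. The case $t=0$ gives (W2). For (W1), apply (4.1) from right to left. The first $k-1$ applications replace $g'(\alpha_b)$ by its mean, and each later one replaces an $f_i$ by its mean.

Given all earlier vertices, or all later vertices, $x_i$ is uniform on $d\ge1/\lambda$ values. Vertices at distance less than $k$ are distinct. If $j-i\ge k$, the positions conditioned on in (W3) all precede $j$ or all follow $i$. This proves (W3).

Finally, $|\Omega|\le k!\Delta n\le\varepsilon^{-C-1}n$ for small $\lambda$. A Hamilton cycle of this walk is a tight Hamilton cycle of $H$. ∎

*Proof of Theorem 1.3 assuming Theorem 4.2.* Take $\ell=c=1$ and $s=b=k-1$, so $|\Omega|=n$. Concatenate uniform ordered edges, each beginning with the last vertex of its predecessor. Put $\varepsilon=2\lambda_0$. The definition of $\lambda(H)$ and the Markov property give (W1) and (W2).

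Applying the definition to indicators gives $|\mathbb P[x_j=y\mid x_i=x]-1/n|\le\lambda_0$ for distinct positions in one edge. The case $x=y$ gives $1/n\le\lambda_0$. The first part of (W3) follows.

Two positions either lie in one edge, and so carry distinct vertices, or are separated by a position shared by two edges. In the latter case, condition on the entire side containing $x_m$, including the shared position. This gives the second part of (W3). ∎

For the rest of the proof, fix a walk as in Theorem 4.2. By (W3), $n\ge1/\varepsilon$. Put $L=2C+2$ and $r=(4L+2)b+\ell$, and choose constants from right to left so that
$$\varepsilon\ll1/R\ll\gamma\ll\theta\ll\beta\ll1/r.$$
Let $N=\lfloor\gamma n/(4r)\rfloor$. **Constants in $O(\cdot)$ depend only on $\ell,c,s,b,C$.** The notation $o(1)$ refers to $\varepsilon\to0$ with all other constants fixed.

## 5. The transfer operator

Let $m_i(z)$ be the average of $z_v$ over $V_i$, and write $m^I=\prod_{i\in I}m_i$ for a set $I$ of positions. On $L^2(\Omega)$, let $\Pi$ be the averaging projection, let $D(z)$ multiply by $\prod_{i\in I_0}z_{x_i}$, and define
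$$(M(z)g)(\alpha)=\mathbb E\Big[g(\alpha_b)\prod_{i\in I_1}z_{x_i}\ \Big|\ \alpha_0=\alpha\Big].$$
Write
$$M=m^{I_1}\Pi+\Xi,\qquad\Pi D\Pi=(m^{I_0}+\xi)\Pi.\tag{5.1}$$
On $\mathbb D_{5R}$, (W1) bounds $\|\Xi\|$ and $|\xi|$ by $\varepsilon$ times a constant depending on $R$.

The matrix $M(DM)^j$ enumerates walks of $j+1$ blocks between two states, recording their interior vertices. Expand it using the first identity in (5.1), and apply the second to each pair of adjacent factors $\Pi$. Then replace the explicit factors $m_i$ by new variables $\mu_i$, leaving $\Xi,\xi,D$ unchanged. Call the result $G_j(z,\mu)$.

This polynomial is homogeneous in each group of variables $((z_v)_{v\in V_i},\mu_i)$, and $G_j(z,m(z))=M(DM)^j$. From now on $G_j$ means $G_j(z,1)$. Put $G(\tau)=\sum_j\tau^jG_j$ and $\rho=\varepsilon^{-1/3}$. Write $u\otimes u'$ for the operator $g\mapsto u\,\mathbb E[u'g]$.

**Lemma 5.1.** *There are holomorphic functions $\Lambda$ and $P^\pm_\alpha$ ($\alpha\in\Omega$) on $\mathbb D_{4R}$, all equal to $1$ at the origin, with the following properties.*

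1. *Uniformly, $\Lambda=1+o(1)$ and $\mathbb E_\alpha|P^\pm_\alpha-1|^2=o(1)$.*
2. *The function $Q(\tau)=(1-\Lambda\tau)G(\tau)$ extends holomorphically to $|\tau|\le\rho$, with $\|Q(\tau)\|\le2$ and $Q_*:=Q(1/\Lambda)=P^+\otimes P^-$.*
3. *For every $j$, $\|G_j-\Lambda^jQ_*\|\le\rho^{-j}$.*

*Proof.* Put $K=\Xi(I-\tau D\Xi)^{-1}$ and
$$u^+=(I+\tau KD)\mathbf 1,\qquad u^-=(I+\tau DK)^{\mathsf T}\mathbf 1,\qquad h=1+\xi+\tau\,\mathbb E[DKD\mathbf 1].$$
Cutting each word in the expansion at its factors $\Pi$ gives
$$G(\tau)=K+\frac{u^+\otimes u^-}{1-\tau h(\tau)}.$$
For $|\tau|\le\rho$, the quantities $\rho\|K\|$, $\|u^\pm-1\|_2$ and $|h-1|$ are $o(1)$. By Rouché's theorem, $1-\tau h(\tau)$ has exactly one zero $\tau_0$ in this disc. It is simple, depends holomorphically on $z$, and equals $1+o(1)$.

Set $\Lambda=1/\tau_0$. By the maximum principle, $f(\tau)=(1-\Lambda\tau)/(1-\tau h(\tau))$ is $1+o(1)$ throughout the disc. Taking $P^+=f(\tau_0)u^+(\tau_0)$ and $P^-=u^-(\tau_0)$ proves (1) and (2). At $z=0$ we have $D=0$ and $h=1$, which gives the values at the origin.

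For (3), apply Cauchy's estimate on $|\tau|=\rho$ to the holomorphic function $(Q(\tau)-Q_*)/(1-\Lambda\tau)$. ∎

For each part of $V$, choose a position in $I_1$ belonging to it. Write $i(v)$ for the position chosen for the part containing $v$, and put $I(v)=[b+\ell]\setminus\{i(v)\}$. Define
$$\hat P_v=\mathbb E\Big[P^-_{\alpha_0}P^+_{\alpha_b}\prod_{i\in I(v)}z_{x_i}\ \Big|\ x_{i(v)}=v\Big],\qquad P_v=\hat P_v+1-m^{I(v)}.$$
Then $P_v(0)=1$.

**Lemma 5.2.** *On $\mathbb D_{2R}$ we have $\mathbb E_\alpha\langle P^\pm_\alpha-1\rangle^2=o(1)$ and $\sum_v\langle P_v-1\rangle=o(n)$.*

*Proof.* The first bound follows from Lemma 5.1(1) and (3.1). By Cauchy–Schwarz, replacing $P^-_{\alpha_0}P^+_{\alpha_b}$ by $1$ changes the second sum by $o(n)$. What remains of $P_v-1$ is
$$e_v=\mathbb E\Big[\prod_{i\in I(v)}z_{x_i}\ \Big|\ x_{i(v)}=v\Big]-m^{I(v)}.$$
Apply (W1) to each part, with the conjugate phase of $e_v$ as the function at position $i(v)$. This gives $\sum_v|e_v|=o(n)$ on $\mathbb D_{4R}$. Each $|e_v|$ is bounded in terms of $R$, so also $\sum_v|e_v|^2=o(n)$. Now use (3.1) and Cauchy–Schwarz. ∎

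## 6. Hubs and the reservoir

The *forward arm* from a state $\alpha$ is $(x_{\ell+1},\dots,x_{2Lb+\ell})$ conditioned on $\alpha_0=\alpha$. Its first $Lb$ entries form the *half-arm*. These end at the states $\alpha_{2Lb}$ and $\alpha_{Lb}$. Backward arms are defined symmetrically, and all assertions about arms apply to both directions.

The matrix $M_1=M(1,\dots,1)$ is doubly stochastic, so (W1) gives $\|M_1^L-\Pi\|\le\varepsilon^L$. Put $p=\theta n/|\Omega|$. Then $\theta\varepsilon^C\le p\le c\theta$.

**Lemma 6.1.** *There is a set of at most $4\theta n$ states, called hubs, with the following properties.*

- **(H1)** *From any state, the half-arm ends at a hub with probability at most $4p$. With probability at least $p/5$, the arm ends at a hub and no vertex is repeated in the state and arm together.*
- **(H2)** *For every vertex $y$, the sum over hubs $\delta$ of $\mathbb P[\text{the half-arm from }\delta\text{ contains }y]$ is $O(\theta)$.*
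- **(H3)** *Every nonempty $Y\subseteq V$ with $|Y|\le\gamma n$ meets at most $10n/\log(n/|Y|)$ hubs.*
- **(H4)** *On $\mathbb D_R$, the product over hubs of $(1+\langle P^+_\delta\rangle)(1+\langle P^-_\delta\rangle)$ is $e^{O(n)}$.*

*Proof.* Choose each state independently with probability $p$. Consider the following rows, as functions of $\delta\in\Omega$:

- for each $\alpha$, the row $p^{-1}M_1^L(\alpha,\delta)$;
- for each $\alpha$, the row $p^{-1}\mathbb P[\text{the arm from }\alpha\text{ creates no repetition and ends at }\delta]$;
- for each $y$, the row $\mathbb P[\text{the half-arm from }\delta\text{ contains }y]$.

By mixing and (W3), all entries are $O(\varepsilon/\theta)$. The column sums are $O(1/p)$. The expected sampled row sums are $1$, $1-O(\varepsilon)$ and $O(\theta)$, respectively. Lemma 3.4 with $\eta=\sqrt\varepsilon$ gives (H1) and (H2), in both directions, with probability at least $e^{-\theta n}$. Summing the first bound in (H1) over all states bounds the number of hubs.

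The number of hubs meeting $Y$ is binomial with mean at most $|Y|$. For $t=10n/\log(n/|Y|)$, it exceeds $t$ with probability at most $(e|Y|/t)^t\le e^{-5n}$. So (H3) fails with probability at most $e^{-n}$.

Finally, let $F(z)$ be the product over hubs of
$$1+\sum_\pm\Big(|P^\pm_\delta|^2+\sum_v|z_v\partial_vP^\pm_\delta|^2\Big).$$
Lemma 5.2 gives $\mathbb EF(z)\le e^{O(\theta n)}\le e^n$ on $\mathbb D_{2R}$. Hence, with probability at least $1-e^{-n}$, the average of $F$ over the torus of radius $2R$ is at most $e^{2n}$. Since $F$ is a sum of squared moduli of holomorphic functions, Poisson's inequality in each variable gives $F\le3^ne^{2n}$ on $\mathbb D_R$. This implies (H4).

As $e^{-\theta n}>2e^{-n}$, all four properties can hold together. ∎

Let $\mathcal N$ consist of the vertices and two symbols $\delta^+,\delta^-$ for each hub $\delta$. Put $P_{\delta^\pm}=P^\pm_\delta$. Then $|\mathcal N|\le2n$, and Lemma 5.2 and (H4) give
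$$\prod_{a\in\mathcal N}(1+\langle P_a\rangle)\le e^{O(n)}\quad\text{on }\mathbb D_R.\tag{6.1}$$

The *nodes* are the elements of $\mathcal N$ and one more symbol $*$, which will correct the residue of $n$ modulo $b$. Choose $b'\in[b,2b)$ with $b'\equiv n\pmod b$, and note that $s\mid b'$. Each node has weighted *options*.

- An option of $\delta^+$ is a forward arm from $\delta$ ending at a hub. Its weight is its probability divided by $p$. For $\delta^-$ use backward arms.
- An option of a vertex $v$ is a block with $x_{i(v)}=v$, extended on both sides by arms ending at hubs. Its weight is its probability given $x_{i(v)}=v$, divided by $p^2$.
- Options of $*$ are defined in the same way, with the unconditioned sequence $(x_1,\dots,x_{b'+\ell})$ in place of the block.

The *vertices of the node* $v$, $\delta^\pm$ or $*$ are $v$, the vertices of $\delta$, or none, respectively. The *body* of an option is its set of vertices, omitting the distinguished position of a vertex node. An option is *proper* if it repeats no vertex and its body avoids the vertices of its node. Bodies have size at most $r$.

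**Lemma 6.2.** *The following hold.*

1. *The proper options of each node have total weight between $1/30$ and $16$.*
2. *For any node and any vertex $y$, the options whose bodies contain $y$ have weight $o(1)$.*
3. *For a set $S$ of nodes and $|Y|\le\gamma n$, the options of nodes in $S$ whose bodies meet $Y$ have total weight $O(\theta)(|S|+|Y|)$.*

*Proof.* Weight an arm ending at a hub by its probability divided by $p$. By (H1), the arms from any state have total weight at most $4$. Let $w_\alpha(Y)$ be the weight of those from $\alpha$ that meet $Y$. We claim that, for every measure $\nu$ on $\Omega$ with $\nu(\alpha)=O(1)$ and total mass $|\nu|$,
$$\sum_\alpha\nu(\alpha)w_\alpha(Y)\le4\sum_\alpha\nu(\alpha)\,\mathbb P[\text{the half-arm from }\alpha\text{ meets }Y]+\chi|\nu|+\varepsilon(|\nu|+|Y|),\tag{6.2}$$
where $\chi=O\big(1/(\theta\log(n/|Y|))\big)$.

By (H1), the first term bounds the arms whose first half meets $Y$. Let $g(\alpha)$ be the probability that the half-arm from $\alpha$ meets $Y$ and ends at a hub. The second halves contribute $p^{-1}\nu M_1^Lg$.

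Reversing the walk and using (H2) and (H3) gives $\sum_\alpha g(\alpha)\le\chi\theta n$. Thus $p^{-1}\nu\Pi g\le\chi|\nu|$. We also have $\sum g^2\le\sum g=O(\varepsilon^{-C}|Y|)$ and $\sum\nu^2=O(|\nu|)$. So the contribution of $M_1^L-\Pi$ is at most
$$p^{-1}\varepsilon^L\,O(\varepsilon^{-C/2})\sqrt{|\nu||Y|}\le\varepsilon(|\nu|+|Y|).$$
This proves (6.2).

Taking $\nu$ to be a point mass and using (W3) gives $w_\alpha(Y)=o(1)$ whenever $|Y|\le r$. With (W3) for the central block, this proves (2).

For hub nodes, (1) is contained in (H1). For other nodes, (H1) gives total weight between $1/25$ and $16$. By (W3) and the preceding bound, only weight $o(1)$ has a repetition in the central block, or an arm meeting the block or the other arm. Since the lower bound $1/25$ counts only arms without internal repetition, (1) follows.

For (3), note that $\chi\le\theta$ because $\gamma\ll\theta$. For hub nodes of one direction, take $\nu$ to be the indicator of their states and use (H2).

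For vertex nodes, let $\nu$ be the sum over $v\in S$ of the laws of $\alpha_b$ (or $\alpha_0$) given $x_{i(v)}=v$. Then $\nu(\alpha)\le n/|\Omega|\le c$. For each part $V_i$, with chosen position $i$, and each position $j\ne i$, (W2) gives
$$\sum_{v\in S\cap V_i}\mathbb P[x_j\in Y\mid x_i=v]\le c|S||Y|/n+\varepsilon\sqrt{|S||Y|}.$$
This bounds both the central blocks and the first term in (6.2). The other arm costs a factor of at most $4$. The node $*$ is treated in the same way, with $\nu$ uniform. ∎

**Lemma 6.3.** *There is $B\subseteq V$ with $|B|\le3\beta n$ such that the following holds for every set $Z$ of at most $N+1$ nodes. One can order $Z$ and choose a proper option for each member so that the bodies are disjoint subsets of $B$, and each body avoids the vertices of all later nodes.*

*Proof.* Include each vertex in $B_0$ independently with probability $\beta$. For any node, the weight of its proper options with body in $B_0$ has mean at least $\beta^r/30$. Its variance is $o(1)$ by Lemma 6.2(2). We may therefore fix $B_0$, of size at most $2\beta n$, so that this weight is at least $\kappa=\beta^r/60$ for all but $o(n)$ nodes.

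Take $q=\lceil\theta^{-1/2}\rceil$ copies of each exceptional node. If $S$ is a set of exceptional nodes and $|Y|\le2rq|S|$, then the options meeting $Y$ have weight $O(\sqrt\theta)|S|<|S|/30$. Lemma 3.2 gives $q$ proper options for each exceptional node, with all bodies disjoint.

Add these bodies to $B_0$ to obtain $B$. For an exceptional node keep only its $q$ options, each with weight $1/q$. For any other node keep its proper options with body in $B_0$. Every node now has weight at least $\kappa$, and Lemma 6.2(3) holds with $O(\sqrt\theta)$ in place of $O(\theta)$.

Since $\theta\ll\beta$, averaging shows that every nonempty $Z'\subseteq Z$ has a node for which options of weight at most $\kappa/2$ have bodies meeting the vertices of the nodes in $Z'$. Discard those options, put this node next in the order, and continue with the rest of $Z'$.

Each node retains weight at least $\kappa/2$. For $S\subseteq Z$ and $|Y|\le2r|S|\le\gamma n$, the weight meeting $Y$ is $O(\sqrt\theta)|S|<\kappa|S|/2$. A second application of Lemma 3.2 finishes the proof. ∎

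## 7. Closing a path system into a cycle

Fix this set $B$, put $A=V\setminus B$, and set $z_v=0$ for $v\in B$ from now on. For $T\subseteq A$ let $n_i(T)=|(A\cap V_i)\setminus T|$. Define
$$\mathcal L(f)=\sum_{T\subseteq A}w_T\,[z^T]f,\qquad w_T=\prod_i\frac{n_i(T)!}{(n/c)^{n_i(T)}}\in[e^{-n},1].$$

**Fact 7.1.** *The functional $\mathcal L$ has the following properties.*

1. *We have $\mathcal L(1)\ge e^{-n}$ and $|\mathcal L(f)|\le2^n|f|_1$.*
2. *If $[z^T]f=0$ whenever $|T|\le N$, then $|\mathcal L(f)|\le2^nR^{-N}|f|_R$.*
3. *Suppose a polynomial $F(z,\mu)$ is homogeneous of degree $|A\cap V_i|$ in the $i$th group of variables, for every $i$. Then $\mathcal L(F(z,1))=[z^A]F(z,m(z))$.*
4. *For every $i$, $|\mathcal L((1-m_i)f)|\le2^nR^{-n/(2c)}|f|_R$.*

*Proof.* Parts (1) and (2) follow from Cauchy's estimate. Part (3) holds because $w_T=[z^{A\setminus T}]\prod_im_i^{n_i(T)}$. For (4), observe that $\mathcal L(m_iz^T)=\mathcal L(z^T)$ unless $T\supseteq A\cap V_i$. In that case $\mathcal L(m_iz^T)=0$ and $|T|\ge n/(2c)$. ∎

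**Proposition 7.2.** *Suppose the walk has no Hamilton cycle. Let $\mathcal P_1,\dots,\mathcal P_t$, with $t\ge1$, be vertex-disjoint paths whose first states $\sigma_j$ and last states $\omega_j$ are hubs. Let $S$ be a set of vertices outside these paths. Suppose the paths and $S$ together have vertex set $B\cup W$, where $W\subseteq A$ and $|W|\le N$. Suppose also that*
$$J=\frac1b\Big(n-\sum_j(|\mathcal P_j|+b-\ell)\Big)-2|S|$$
*is an integer. Then*
$$\Big|\mathcal L\Big(z^W\Lambda^J\prod_jP^-_{\sigma_j}P^+_{\omega_j}\prod_{v\in S}P_v\Big)\Big|\le e^{O(n)}R^{-N}.$$

*Proof.* We have $t+|S|\le4\beta n$ and $n/(2b)\le J\le n$.

First replace each $P_v$ by $\hat P_v$. By telescoping and (6.1), this changes the argument of $\mathcal L$ by $\sum_i(1-m_i)f_i$, where $|f_i|_R\le e^{O(n)}R^{O(\beta n)}$. Fact 7.1(4) shows that the change is within the required bound.

Next expand each $\hat P_v$ as an average over blocks through $v$. A choice of blocks contributes zero if its monomial, multiplied by $z^W$, contains a square or a variable from $B$. Otherwise the blocks are further disjoint paths, and including them as paths leaves $J$ unchanged.

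It therefore suffices to treat $t\le4\beta n$ disjoint paths with arbitrary end states, vertex set $B\cup T$ and $J\ge n/(2b)$. For such paths we prove
$$\Big|\mathcal L\Big(z^T\Lambda^J\prod_jP^-_{\sigma_j}P^+_{\omega_j}\Big)\Big|\le R^{-N}.\tag{7.1}$$

For $\Omega\times\Omega$ matrices $X,X'$ put
$$\operatorname{Ham}(X;X')=\sum_\pi X'(\omega_1,\sigma_{\pi(1)})\prod_{j\ge2}X(\omega_j,\sigma_{\pi(j)}),$$
where $\pi$ ranges over the $t$-cycles. The $\sigma_j$ are distinct, as are the $\omega_j$. Lemma 3.3 and linearity in $X'$ therefore give
$$|\operatorname{Ham}(X;X')|\le e^{O(n)}\|X'\|\quad\text{if }\|X\|\le4.\tag{7.2}$$

Let $I=\lfloor J/2\rfloor$ and $F_i=[\tau^i]\operatorname{Ham}(G(\tau);G_{J-i})$ for $0\le i\le I$. Restore the variables $\mu$ in $z^TF_i$ and substitute $\mu=m(z)$. The resulting polynomial enumerates closed walks of length $n$ that contain all the given paths. It has the degrees required in Fact 7.1(3), and an occurrence of $z^A$ would be a Hamilton cycle. Hence
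$$\mathcal L(z^TF_i)=0.\tag{7.3}$$

Now consider
$$H(\tau)=\operatorname{Ham}(Q(\tau);Q_*)=(1-\Lambda\tau)^{t-1}\operatorname{Ham}(G(\tau);Q_*).$$
By Lemma 5.1 and (7.2), it is holomorphic and bounded by $e^{O(n)}$ on $|\tau|\le\rho$. Moreover,
$$H(1/\Lambda)=(t-1)!\,|\Omega|^{-t}\prod_jP^-_{\sigma_j}P^+_{\omega_j}.$$
Truncate its Taylor series at degree $I$. Up to an error $e^{O(n)}\rho^{-I}$, this expresses $\Lambda^JH(1/\Lambda)$ as
$$\sum_{i\le I}e_i\,[\tau^i]\operatorname{Ham}\big(G(\tau);\Lambda^{J-i}Q_*\big),\qquad e_i=\sum_{j\le I-i}(-1)^j\binom{t-1}j.$$
The $e_i$ do not depend on $z$, and $|e_i|\le2^t$.

On $|\tau|=1/4$ we have $\|G(\tau)\|\le4$. By Lemma 5.1(3), (7.2) and Cauchy's estimate, replacing $\Lambda^{J-i}Q_*$ by $G_{J-i}$ costs another $e^{O(n)}\rho^{-I}$. The sum then becomes $\sum_ie_iF_i$.

By (7.3) and Fact 7.1(1), the left side of (7.1) is at most
$$e^{O(n)}\rho^{-I}\frac{|\Omega|^t}{(t-1)!}\le e^{O(n)}\varepsilon^{n/(15b)-4C\beta n}\le R^{-N}.$$
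Here we used $n^t/(t-1)!\le ne^n$ and $I\ge n/(5b)$. ∎

## 8. Lagrange inversion

*Proof of Theorem 4.2.* Suppose there is no Hamilton cycle. Write
$$1=\sum_{Z\subseteq\mathcal N}F_Z,\qquad F_Z=\prod_{a\in Z}(1-P_a^2)\prod_{a\in\mathcal N\setminus Z}P_a^2.$$
We claim that, for every $Z$,
$$|\mathcal L(F_Z)|\le e^{O(n)}R^{-N}.\tag{8.1}$$
Summing over $Z$ then gives $e^{-n}\le\mathcal L(1)\le e^{O(n)}R^{-N}$. This is false, since $N\ge\gamma n/(8r)$ and $1/R\ll\gamma$.

By (6.1), $|F_Z|_R\le e^{O(n)}$. Also $F_Z$ vanishes to order at least $|Z|$ at the origin. If $|Z|>N$, Fact 7.1(2) proves (8.1). Assume therefore that $|Z|\le N$, and choose options for $Z^*=Z\cup\{*\}$ by Lemma 6.3.

**A forest of options.** The *children* of $a\in Z^*$ are the following nodes:

- the vertices in the body of its option;
- $\delta^+$, if the option has a forward arm ending at $\delta$;
- $\delta^-$, if the option has a backward arm ending at $\delta$.

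Since the bodies are disjoint, every node has at most one parent. A child in $Z^*$ precedes its parent in the order of Lemma 6.3. We thus obtain a forest on all the nodes, in which $*$ and the vertices of $A$ are among the roots.

For $W\subseteq A$, define the *active* nodes from the roots downwards. The node $*$ is active. A vertex of $A$ is active if and only if it lies in $W$. A vertex of $B$ is active if and only if it has no active parent. A hub node is active if and only if it has an active parent.

Take the option of $*$ and the options of the active vertices in $Z$. Whenever an end is a hub node in $Z$, extend it by that node's option, and repeat. This produces vertex-disjoint paths.

Let $S(W)$ be the set of active nodes outside $Z^*$. Its hub nodes are exactly the ends of these paths. Its vertices lie outside the paths, and together with the paths they cover exactly $B\cup W$.

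The exponent $J(W)$ in Proposition 7.2 is obtained from the integer $(n-b')/b-4L-1$ by subtracting:

- $4L+2$ for each active vertex in $Z$;
- $2L$ for each active hub node in $Z$;
- $2$ for each active vertex outside $Z$.

Put $U_W=z^W\Lambda^{J(W)}\prod_{a\in S(W)}P_a$. Proposition 7.2 and (6.1) give
$$|\mathcal L(U_W)|\le e^{O(n)}R^{-N},\qquad|U_W|_R\le e^{O(n)}R^{|W|}\qquad(|W|\le N).\tag{8.2}$$

**The expansion.** Whether $v\in W$ affects only the tree rooted at $v$. Consequently,
$$U_W=U_\varnothing\prod_{v\in W}\frac{z_v\psi_v}{\varphi_v},$$
where
$$\psi_v=\prod_{a\in S(\{v\})\setminus S(\varnothing)}P_a,\qquad\varphi_v=\Lambda^{J(\varnothing)-J(\{v\})}\prod_{a\in S(\varnothing)\setminus S(\{v\})}P_a.$$
The sets indexing these products are disjoint for different $v$, and $\sum_v|J(\varnothing)-J(\{v\})|=O(n)$.

Apply Lemma 3.1 with $f=F_Z/U_\varnothing$ and $g_v=\varphi_v/\psi_v$. Modulo the squares of the variables, we obtain $F_Z\equiv\sum_W\kappa_WU_W$, where
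$$\kappa_W=[z^W]\ \frac{F_Z}{U_\varnothing\prod_{v\in W}\psi_v^2}\cdot\det\big(\delta_{uv}\varphi_v\psi_v-\psi_vz_u\partial_u\varphi_v+\varphi_vz_u\partial_u\psi_v\big)_{v,u\in W}.$$

Each $P_a$ occurs at most twice in the denominator, and only for $a\notin Z$. These factors cancel against $F_Z$. So the fraction is holomorphic on $\mathbb D_R$, where it is bounded by $e^{O(n)}$.

Row $v$ of the matrix has Euclidean norm at most $\langle\varphi_v\rangle\langle\psi_v\rangle$. By (3.1), $\langle\Lambda^{\pm1}\rangle\le2$. Hadamard's inequality, (3.1) and (6.1) now bound the determinant by $e^{O(n)}$ on $\mathbb D_R$. Therefore
$$|\kappa_W|\le e^{O(n)}R^{-|W|}.$$

Let $\Phi=\sum_{|W|\le N}\kappa_WU_W$. By (8.2), $|\Phi|_R\le e^{O(n)}$ and $|\mathcal L(\Phi)|\le e^{O(n)}R^{-N}$. Since $z^W$ divides $U_W$, the difference $F_Z-\Phi$ has no multilinear term of degree at most $N$. Fact 7.1(2) gives (8.1), and the theorem follows. ∎

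## 9. Concluding remarks

The first reduction in Section 4 also works for $k=2$. In that case $|\Omega|=n$, so no upper bound on the degree is needed. Theorem 4.2 therefore gives another proof of the Krivelevich–Sudakov conjecture, without rotations or linking structures.

We have not removed the bound $\Delta\le\lambda^{-C}$ from Theorem 1.1, although we expect it to be unnecessary. It lets every state reach a hub in boundedly many steps, and it controls the factor $|\Omega|^t$ in Proposition 7.2.

Our theorems assume regularity, so they do not contain the hitting-time theorem of [22]. It is natural to ask for a hypergraph version of the full result of [8]. Does a loose Hamilton cycle exist whenever $(k-1)\mid n$, any $k$ disjoint sets of size $\varepsilon n$ span a crossing edge, and small sets satisfy a Haxell-type expansion condition?

Finally, the proof gives no efficient algorithm. We do not know whether the cycles in Theorems 1.1 and 1.3 can be found in polynomial time.
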